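\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\df}{\bfseries}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\s}{\mathfrak s}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\li}{\mathfrak l}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\begin{document}
\title[Symmetry of closed Lorentz manifolds]
{From infinitesimal to global symmetry\\ on closed Lorentz manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
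A closed Lorentz manifold whose local isometries have a dense orbit is
shown to be locally homogeneous. A closed, locally homogeneous Lorentz
manifold is shown to have a homogeneous universal cover. The dimension is
arbitrary and the metric is only assumed smooth.

The first result settles, for Lorentz metrics, the question of whether the
open orbit in Gromov's open-dense theorem is everything. The second extends
the completeness theorems of Carri\`ere and Klingler from constant curvature
to all homogeneous Lorentz geometries.
\end{abstract}
\maketitle

\section{Introduction}
Curvature detects infinitesimal symmetry, but what one hopes to find in the
end is a group. In Blaom's formulation \cite{B06}, a geometric structure
determines a Cartan algebroid whose parallel sections are the infinitesimal
symmetries. If this algebroid is flat, then a Lie algebra acts on the
universal cover. Two gaps separate such a statement from homogeneity. The
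symmetries may be transitive on an open set only, and the action may fail to
integrate.

For closed Riemannian manifolds neither gap occurs, by Singer's theorem
\cite{Singer}. His argument rests on the compactness of the orthogonal
group. For indefinite metrics each gap is the subject of a well-known
problem.

The first problem comes from Gromov's open-dense theorem \cite{Gromov}: if
the local isometries of a rigid geometric structure have a dense orbit, then
that orbit is open. Must it be the whole of a closed pseudo-Riemannian
manifold? See \cite{DG} and \cite{Frances}. For affine connections it need
not be, even on a closed analytic surface \cite{DGu}.

The second problem is to decide whether a closed, locally homogeneous
manifold is a quotient of a homogeneous space. One cannot assume at the
outset that there is a homogeneous space on which to model it
\cite{Kowalski}. Accordingly, the reconstruction theory of \cite{B13} takes
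the existence of a model, and completeness, as hypotheses.

Here both problems are solved for Lorentz metrics, in every dimension.
Together the solutions say that \emph{a closed Lorentz manifold whose local
isometries have a dense orbit is a double coset space
$\Gamma\backslash G/H$}. Most of the steps end in the same way: a failure of
symmetry produces a complete vector field of constant non-zero divergence on
a manifold of finite volume.

Metrics of signature $(p,q)$ with $p,q\ge2$ are not treated, and we have no
answer to either question for them.

\subsection*{Paper outline}
Theorems A and B are stated in Sect.\,\ref{results}, with their immediate
consequences. In Sect.\,\ref{structures} we sort the curvature of a locally
homogeneous metric into three types and describe the associated reduction of
the frame bundle. Only one type can degenerate. It is studied in
Sect.\,\ref{null}, where the key identity (Proposition \ref{key}) is derived
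and Theorem A is proved. Sect.\,\ref{complete} proves Theorem B, one type at
a time.

\subsection*{Background}
To our knowledge, Theorem A was previously known only up to dimension three.
There it is due to Dumitrescu \cite{Dumitrescu} for analytic metrics, and to
Frances \cite{Frances} for smooth metrics under the stronger assumption that
the group of \emph{global} isometries has a dense orbit. Theorem B is due to
Carri\`ere \cite{Carriere} for flat metrics, to Klingler \cite{Klingler} for
constant curvature, and to Dumitrescu and Zeghib \cite{DZ} in dimension
three. For pp-waves, Brinkmann metrics and certain symmetric products, see
the completeness theorems of \cite{LS}, \cite{MZ} and \cite{LM}.

Several ideas are borrowed. The reduction in \ref{reduction} is Singer's;
see \cite{Pecastaing} for a general version. Boost weights, and their link
with lightlike geodesic foliations, are familiar in relativity \cite{CHP}.
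The picture of an incomplete structure bounded by lightlike hyperplanes is
that of Carri\`ere and Klingler. Our derivation of it in \ref{cc} uses a
Lipschitz estimate in the spirit of Zeghib \cite{Zeghib}. The Stokes argument
in \ref{warped} is adapted from Goldman and Hirsch \cite{GH}.

\section{Local and global symmetry}\label{results}
\subsection{The results}
Manifolds are smooth and connected, and {\df closed} means compact without
boundary. Two points of a Lorentz manifold $(M,g)$ lie in the same
{\df orbit} if an isometry between open subsets takes one to the other. If
there is a single orbit, then $M$ is {\df locally homogeneous}.

\begin{theoremA}
A closed Lorentz manifold with a dense orbit is locally homogeneous. If the
metric is real analytic, it suffices that some orbit have an interior point.
\end{theoremA}

\begin{theoremB}
Let $M$ be a closed, locally homogeneous Lorentz manifold. Then every Killing
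field of the universal cover $\tilde M$ is complete, and the isometry group
of $\tilde M$ acts transitively.
\end{theoremB}

\begin{corollary}\mbox{}
\begin{enumerate}
\item If the isometry group of a closed Lorentz manifold has a dense orbit,
then the universal cover is homogeneous.
\item Let a connected Lie group $G$ act transitively and isometrically on a
Lorentz manifold $\X$. Then the developing map of every closed
$(G,\X)$-manifold is a covering of $\X$.
\item A closed, locally symmetric Lorentz manifold is geodesically complete.
\end{enumerate}
\end{corollary}
\begin{proof}
The first claim combines the two theorems. In the second, the Lie algebra of
$G$ pulls back to complete vector fields on $\tilde M$. So the universal
cover of $G$ acts transitively on $\tilde M$, and the developing map is
equivariant. In the third, every geodesic of $\tilde M$ is an integral curve
of a Killing field.
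\end{proof}

\subsection{The role of compactness}
Theorem A is not a local fact. Let $g_0$ be the bi-invariant metric of
curvature $-1$ on
$\mathrm{SL}_2(\R)=\{\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\}$,
and put
\[ g=g_0+c^4(a\,dc-c\,da)^2. \]
This analytic Lorentz metric is invariant under $-1$, under left and right
multiplication by upper unipotent matrices, and under
$x\mapsto\operatorname{diag}(t^2,t^{-2})\,x\operatorname{diag}(t,t^{-1})$.
These maps act transitively on $\{c\ne0\}$. However,
$\operatorname{Ric}+2g$ is a non-zero constant multiple of $g-g_0$, and so
vanishes exactly where $c=0$. (The example appears to conflict with the
local statement of \cite{DM}. Neither is used below.)

\section{Homogeneous structures}\label{structures}
From now on $M$ is a closed Lorentz manifold. Norms $|\cdot|$ of tangent
vectors, and lengths of curves, refer to an auxiliary Riemannian metric. The
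letter $C$ denotes various constants.

\subsection{Weights}
Let $(V,g)$ be Minkowski space of dimension $\dim M$. Choose null vectors
$Z,T$ with $g(Z,T)=1$. Their orthogonal complement $E$ is Euclidean, with
inner product $\ip\cdot\cdot$. Identify $\so(V)$ with $\Lambda^2V$ by
\[ (u\wedge v)x=g(v,x)u-g(u,x)v, \]
and put $H=Z\wedge T$. The eigenvalues of $H$ on tensors are called
{\df weights}. Thus $Z$, $E$, $T$ have weights $1,0,-1$, as do the three
summands of
\[ \so(V)=(E\wedge Z)\oplus(\R H\oplus\so(E))\oplus(E\wedge T). \]
Write $a_\phi=\exp((\log\phi)H)$ and $n_z=\exp(z\wedge Z)$, for $\phi>0$ and
$z\in E$. A {\df boost} is a conjugate of some $a_\phi\ne1$. A tensor is
{\df aligned} with the line $\R Z$ if it has no component of negative
weight. This condition does not depend on $T$.

We use the Kostant--Rosenlicht theorem: the orbits of a connected unipotent
linear group are closed. This applies to the group $\{n_z\}$.

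\subsection{Three types of curvature}\label{types}
For an orthonormal frame $p$, let $\kappa^j(p)$ be the tensor on $V$
representing $\nabla^jR$. Fix a frame $p_0$, and put $w^j=\kappa^j(p_0)$ and
$w=(w^0,w^1,\dots)$.

The stabilizer of $w$ in $\mathrm O(V)$ is a decreasing intersection of
algebraic sets. So are the set of null lines with which $w$ is aligned, and
the subspace $E_1$ defined in \ref{zero}. Fix $r$ so large that all three
are already determined by $w^0,\dots,w^{r-1}$. Let $\mathcal O$ be the
$\mathrm O(V)$-orbit of $(w^0,\dots,w^r)$; in statements about $\mathcal O$
we write $w$ for this truncation. Let $S$ be the identity component of the
stabilizer, and $\s$ its Lie algebra.

We say that $w$ is of {\df compact type} if it is aligned with no null line,
of {\df boost type} if it is fixed by a boost, and of {\df null type}
otherwise.

\begin{lemma}
In compact type $S$ is compact. In compact and boost type $\mathcal O$ is
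closed. In null type $w$ is aligned with exactly one line and, for suitable
$Z$ and $T$,
\begin{equation}\label{S}
S=K\ltimes\exp(D\wedge Z),
\end{equation}
where $D\subset E$ is a subspace and $K\subset\mathrm{SO}(E)$ is a compact
connected group.
\end{lemma}
\begin{proof}
Suppose $g_iw$ is bounded while $g_i\to\infty$. Write
$g_i=k_ia_{\phi_i}k_i'$, with $k_i,k_i'$ in a maximal compact subgroup and
$\phi_i\to0$. If $k'$ is a limit point of the $k_i'$, then $k'w$ has no
component of negative weight. So in compact type the orbit map is proper.

If $Hw=0$, the Iwasawa decomposition exhibits $\mathcal O$ as the saturation
of the closed set $\{n_zw\}$ by a compact group. So $\mathcal O$ is closed.

A tensor aligned with two lines is fixed by the boosts preserving both. In
null type the line $\R Z$ is therefore unique, and $S$ preserves it. If an
element of $S$ rescaled $Z$, its hyperbolic Jordan component would be a
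boost fixing $w$. So $S$ fixes $Z$, and \eqref{S} is its Levi decomposition.
\end{proof}

\subsection{The reduction}\label{reduction}
Consider the set of points over which $(\kappa^0,\dots,\kappa^r)$ takes
values in $\mathcal O$, and \emph{assume it is open}. The frames with
$\kappa^j=w^j$ for $j\le r$ form a principal bundle over it. Let $\theta$ be
the solder form and $\omega$ the Levi-Civita connection form. Along this
bundle we have $\omega\cdot w^j=w^{j+1}(\theta)$ for $j<r$. Hence there is a
linear map $\tau\colon V\to\so(V)$, unique modulo $\s$, such that
$\omega-\tau\circ\theta$ takes values in $\s$. By induction, $\kappa^j=w^j$
along the bundle for all $j$, and
\begin{equation}\label{next}
w^{j+1}(v)=\tau(v)\cdot w^j.
\end{equation}

Let $P$ be a component of the bundle, lying over an open set $U\subset M$.
Then $P/S$ is a finite cover of $U$. We work on this cover without change of
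notation; note that its volume is finite.

More generally, by a {\df homogeneous structure} we mean any reduction $P$
to a connected closed subgroup, over a finite cover of an open set, on which
$\kappa^j=w^j$ for all $j$ and $\omega\equiv\tau\circ\theta$ for a constant
$\tau$. The congruence is modulo the Lie algebra of the subgroup, again
denoted $\s$. The equivariance of $\omega$ and the structure equations give,
modulo $\s$,
\begin{gather}
\operatorname{Ad}(s)\tau(v)\equiv\tau(sv),\qquad
[B,\tau(v)]\equiv\tau(Bv)\qquad(s\in S,\ B\in\s),\label{equiv}\\
R(v,v')\equiv[\tau(v),\tau(v')]-\tau\big(\tau(v)v'-\tau(v')v\big).
\label{gauss}
\end{gather}

\subsection{Constant vector fields}\label{constant}
The form $(\theta,\omega-\tau\circ\theta)$ is an absolute parallelism of $P$
with constant structure functions. So $\li=V\oplus\s$ is a Lie algebra of
vector fields on $P$, which we call {\df constant}. The $V$-components of
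the brackets $[v,v']$ and $[B,v]$ are $\tau(v)v'-\tau(v')v$ and $Bv$. In the
language of \cite{B06}, $TP/S$ is a locally symmetric Cartan algebroid.

Let $L$ be the simply connected group of $\li$. The parallelism defines a
local diffeomorphism $\dev\colon\tilde P\to L$. Right-invariant vector fields
pull back to $\tilde P$ and descend to Killing fields of $\tilde U$, which
span every tangent space. So $U$ is locally homogeneous, and its metric is
analytic. When $S$ is the group of \ref{types}, all Killing fields arise in
this way.

If the constant fields are complete, then $\dev$ is a diffeomorphism, and
these Killing fields are complete. By a theorem of Palais \cite{Palais}, it
is enough that a set of constant fields spanning $\li$ be complete.

An integral curve of a constant field $A$ has the form
$\sigma(t)\exp(t\,\omega(A))$, with $\sigma$ a parallel frame. This gives
the following {\df continuation principle}: the curve extends past a finite
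time if its projection has finite length and stays in a compact subset of
$U$.

An $S$-fixed vector $X\in V$ defines an {\df invariant} vector field on $U$.
Its divergence is the constant
\begin{equation}\label{div}
\dv X=\tr\big(v\mapsto\tau(v)X\big).
\end{equation}
Because the volume is finite, \emph{a complete invariant vector field has
zero divergence.}

\subsection{The part of weight zero}\label{zero}
Suppose $w$ is aligned with $\R Z$. Let $w_0$ be its component of weight
zero, and put
\[ E_1=\{z\in E:(z\wedge Z)\cdot w_0=0\},\qquad E_2=E\ominus E_1,\qquad
V_1=\R Z\oplus E_1\oplus\R T. \]
Subscripts $1$ and $2$ on vectors denote components in $V_1$ and $E_2$. By
the representation theory of $\mathfrak{sl}_2$, a tensor of weight zero is
killed by $z\wedge Z$ if and only if it is killed by $z\wedge T$. So the
annihilator of $w_0$ is
\[ \s_0=\so(V_1)\oplus\mathfrak k_0,\qquad\mathfrak k_0\subset\so(E_2). \]

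\begin{lemma}
Suppose that $E_1\ne0$, and that the tensor $\tau$ has no component of
negative weight. Let $\tau_0$ be its component of weight zero. Then there is
$h\in E_2$ such that the component of $\tau_0(v)$ in $E_2\wedge V_1$ is
$h\wedge v_1$, for all $v\in V$. Moreover, the restriction of $w^0_0$ to
$V_1$ is a tensor of constant curvature $c$.
\end{lemma}
\begin{proof}
By \eqref{next}, $w_0^{j+1}(v)=\tau_0(v)\cdot w_0^j$. Applying
$B\in\so(V_1)$ gives $[B,\tau_0(v)]-\tau_0(Bv)\in\s_0$. So the component in
question is an $\so(V_1)$-equivariant map $V\to E_2\otimes V_1$. Since
$\dim V_1\ge3$, Schur's lemma gives the first claim. The second follows from
$\so(V_1)$-invariance.
\end{proof}

\section{Curvature of null type}\label{null}
In this section $w$ is of null type and $P\to U$ is as in \ref{reduction}.
The vector $Z$ defines an invariant null vector field on $U$. Let $\F$ be the
hyperplane field $Z^\perp$.

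\subsection{Degeneration}\label{degen}
The field $Z$ measures the approach to the boundary of $U$.
\begin{lemma}
The function $|Z|$ is bounded, and the sets $\{|Z|\ge\epsilon\}$ are compact
subsets of $U$. The frames of $P$ send the unit ball of $E_2$ to a bounded
subset of $TM$.
\end{lemma}
\begin{proof}
Each $p\in P$ can be written $\bar p\,n_za_\phi$, with $\bar p$ in a fixed
compact subset of the frame bundle of $M$. Then $\phi$ is comparable to
$|Z|$. The tensor
\[ n_za_\phi w=a_\phi n_{z/\phi}w \]
is the curvature jet at $\bar p$, and so is bounded.

If $\phi\to\infty$ along a sequence, then $n_{z/\phi}w\to w_0$. So $w_0$ lies
in the closed set $\{n_zw\}$, and $w$ is of boost type, a contradiction. If
$\phi$ stays in a compact subset of $(0,\infty)$, closedness of the same set
shows that all limits of $a_\phi n_{z/\phi}w$ lie in $\mathcal O$. This
proves the first sentence.

The component of weight one of $n_za_\phi w$ is
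$\phi w_1+(z\wedge Z)\cdot w_0$, where $w_1$ is that of $w$. So $z$ is
bounded modulo $E_1$. For $e\in E_2$, the vector $p(e)=\bar p(e-\ip zeZ)$ is
therefore bounded.
\end{proof}

\subsection{The weights of $\tau$}\label{weights}
\begin{lemma}
One may choose $\tau$ with no component of negative weight. A curve of finite
length tangent to $\F$ stays in a compact subset of $U$.
\end{lemma}
\begin{proof}
Take a geodesic with initial velocity $v\in Z^\perp$, and a parallel frame
along it starting in $P$. In this frame $\kappa^j$ is analytic, and its
derivatives $w^{j+k}(v,\dots,v)$ are aligned with $\R Z$. By uniqueness of
the aligned line, $\R Z$ is parallel along the geodesic. Thus
\[ \tau(v)Z=\lambda(v)Z\qquad(v\in Z^\perp) \]
for a linear form $\lambda$. By \eqref{div}, $\dv Z=\lambda(Z)$.

Along an integral curve of $Z$, the derivative of $\log|Z|$ is bounded by
$|\lambda(Z)|+C|Z|$. By Lemma \ref{degen}, $Z$ is complete. Hence
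$\lambda(Z)=0$.

It follows that $|\lambda(v)|\le C\sqrt{g(v,v)}$ on $Z^\perp$. So $\log|Z|$
is Lipschitz along curves tangent to $\F$, which proves the second claim.

For the first, it remains to arrange that $A=\tau(Z)$ lies in $E\wedge Z$.
Since $AZ=0$, we have $A^k\cdot w^j=w^{j+k}(Z,\dots,Z)$. This tensor has
weight at least $k$, so it vanishes for large $k$. The semisimple part of
$A$ therefore kills $w$, and may be discarded. The nilpotent part lies in
$E\wedge Z$.
\end{proof}

\subsection{Completeness along $\F$}\label{leafwise}
Neither $\tau$ nor $R$ has a component of negative weight, so the bracket of
$\li$ respects the filtration by weight. In particular,
\[ \q=Z^\perp\oplus\s \]
is a subalgebra of codimension one, and $\m=\R Z\oplus(D\wedge Z)$ is an
abelian ideal of $\q$.

\begin{lemma}
The constant fields in $\q$ are complete.
\end{lemma}
\begin{proof}
The fields in $\m$ are complete, because $Z$ is complete on $U$. Let
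$A\in\q$, and choose a reduction $P_K\subset P$ to $K$. There is a unique map
$m_1\colon P_K\to\m$ such that $A+m_1$ is tangent to $P_K$ and projects to
vectors orthogonal to $Z$ for the auxiliary metric. These projections lie in
$\F$ and have constant $g$-norm, so they are bounded. By Lemma
\ref{weights}, the field $A+m_1$ is complete on $P_K$.

Let $p_1(t)$ be one of its integral curves. Then $p_1(t)\exp m(t)$ is an
integral curve of $A$ whenever $m(t)\in\m$ satisfies
$\dot m=[m,A]-m_1(p_1(t))$. This equation is linear, so its solutions exist
for all time. Every point of $P$ lies on such a curve.
\end{proof}

\subsection{A consequence of zero divergence}\label{key}
We will need the next result for a second homogeneous structure too. So let
$P$ be any homogeneous structure of null type whose group has the form
\eqref{S}, and whose $\tau$ has no component of negative weight. Write
\[ \tau_0(T)=\mu\wedge T,\qquad\tau_0(Z)=\nu\wedge Z,\qquad
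\tau_0(e)=\lambda(e)H+\Gamma(e)\quad(e\in E), \]
where $\mu,\nu\in E$ and $\Gamma(e)\in\so(E)$. We may take $\nu\perp D$. By
\eqref{equiv}, $\mu$ and $\nu$ are fixed by $K$.

Note that $D\subset E_1$, and put $J=E_1\ominus D$. The group
$\exp(D\wedge Z)$ fixes $J$ pointwise. So every $K$-fixed vector of $J$
defines an invariant vector field tangent to $\F$.

\begin{proposition}\mbox{}
\begin{enumerate}
\item We have $\lambda(d)=-\ip\mu d$ for $d\in D$. If $D\ne0$, then
$\nu\equiv\mu\pmod D$.
\item If every invariant vector field tangent to $\F$ has zero divergence,
then $\mu+\nu$ is orthogonal to $J$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply \eqref{equiv} with $B=d\wedge Z$, first to $v=T$ and then to
$v=e\in E$. The components of lowest weight give
\begin{gather}
\lambda(d)=-\ip\mu d,\qquad
\Gamma(d)\equiv\mu\wedge d\pmod{\operatorname{Lie}K},\notag\\
\Gamma(e)d\equiv\ip de\,\nu\pmod D.\label{GammaD}
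\end{gather}
Taking $e=d$ proves the first claim.

For the second we may assume $E_1\ne0$, and we put $k=\dim E_1$. Let $R_0$
be the part of $R$ of weight zero. Then \eqref{gauss} gives
\begin{align*}
R_0(e,T)&=\big(\Gamma(e)\mu-\ip\mu e\mu\big)\wedge T,\\
R_0(e,Z)&\equiv\big(\Gamma(e)\nu-\ip\nu e\nu\big)\wedge Z\pmod{D\wedge Z}.
\end{align*}
By Lemma \ref{zero}, $\mu_2=\nu_2=h$. By the same lemma,
$(\Gamma(e)h)_1=-|h|^2e$ for $e\in E_1$, while $\Gamma(e)$ preserves $E_1$
for $e\in E_2$. Taking components in $E_1$ in the first equation, we find
\[ (\Gamma(e)\mu_1)_1=\ip{\mu_1}e\mu_1+(c+|h|^2)e\qquad(e\in E_1). \]
Since $\Gamma(e)$ is skew, pairing with $\mu_1$ shows that
$c+|h|^2=-|\mu_1|^2$ if $\mu_1\ne0$. If $\mu_1=0$, the same identity is
immediate. Thus
\begin{equation}\label{riccati}
(\Gamma(e)\mu_1)_1=\ip{\mu_1}e\mu_1-|\mu_1|^2e\qquad(e\in E_1).
\end{equation}
In particular, the endomorphism $e\mapsto\Gamma(e)\mu_1$ of $E$ has trace
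$(1-k)|\mu_1|^2$. If $D=0$, all of this holds for $\nu_1$ as well.

For an $S$-fixed $X\in E$, formula \eqref{div} reads
\[ \dv X=\tr\big(e\mapsto\Gamma(e)X\big)-\ip{\mu+\nu}X. \]
Suppose $D=0$, so that $J=E_1$. For $X=\mu_1+\nu_1$ we obtain
\[ 0=\dv X=(1-k)\big(|\mu_1|^2+|\nu_1|^2\big)-|X|^2. \]
Hence $X=0$, as required.

Suppose $D\ne0$. Then $\mu$ and $\nu$ have the same component $X$ in $J$, and
$\mu_1=X+\mu_D$ with $\mu_D\in D$. By \eqref{GammaD}, $\Gamma(X)$ preserves
$D$, so $\ip{\Gamma(X)\mu_1}X=0$. By \eqref{riccati}, this says
$|X|^4=|\mu_1|^2|X|^2$. If $X\ne0$, it follows that $X=\mu_1$. But then
$\dv X=-(k+1)|X|^2\ne0$. So $X=0$.
\end{proof}

\subsection{Proof of Theorem A}
Choose $p_0$ over a point of the dense orbit. Then
$(\kappa^0,\dots,\kappa^r)$ takes all its values in the closure of
$\mathcal O$. In the analytic case, choose $p_0$ over an interior point of an
orbit; the values then lie in the real Zariski closure of $\mathcal O$. An
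orbit of a real algebraic group is open in either closure. So the assumption
of \ref{reduction} holds, and $U$ is open and locally homogeneous. We must
show that $U$ is closed. By Lemma \ref{types}, we may assume that $w$ is of
null type.

By Lemma \ref{leafwise}, invariant vector fields tangent to $\F$ are
complete, and so have zero divergence. Proposition \ref{key} gives
\begin{equation}\label{perp}
\mu+\nu\perp J.
\end{equation}

If $U$ is not closed, there is a geodesic $\gamma\colon[0,1]\to M$ with
$\gamma([0,1))\subset U$ and $\gamma(1)\notin U$. Lift $\gamma|_{[0,1)}$ to
$P$, and write its velocity in the resulting frame as
\[ u=yT+x+\zeta Z,\qquad x\in E. \]
The geodesic equation is $\dot u=-\tau(u)u-Bu$, with $B(t)\in\s$. By Lemma
\ref{degen}, $y=g(Z,\dot\gamma)$ and $x_2$ are bounded, and $y\to0$ as
$t\to1$. Since $BZ=0$, we have
\begin{equation}\label{ydot}
\dot y=g\big(u,\tau(u)Z\big)=y\big(\lambda(x)+\ip\mu x+by\big),
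\end{equation}
for a constant $b$. So $y$ vanishes nowhere or everywhere. The latter is
excluded by Lemma \ref{weights}. Changing the lift by elements $n_d$ with
$d\in D$, we can therefore arrange that $x\perp D$. Then $x=x_J+x_2$, with
$x_J\in J$.

The element $B$ preserves $J$, so
\[ \tfrac12\tfrac{d}{dt}|x_J|^2=-g\big(\tau(u)u,x_J\big). \]
For $e\in E$, the number $g(\tau(v)v',e)$ vanishes whenever the weights of
$v$ and $v'$ have a positive sum. So the only term on the right that involves
$\zeta$ is $-y\zeta\ip{\mu+\nu}{x_J}$. This is zero by \eqref{perp}. The
term of degree three in $x$ is
\[ -\ip{\Gamma(x)x}{x_J}=-\ip{\Gamma(x)x_2}{x_J}, \]
and each remaining term contains a factor $y$. Since $y$ and $x_2$ are
bounded,
\[ \tfrac{d}{dt}|x_J|^2\le C\big(1+|x_J|^2\big). \]
So $x$ is bounded. By \eqref{ydot}, $\log|y|$ is then bounded, contradicting
$y\to0$. \qed

\section{Completeness}\label{complete}
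We turn to Theorem B. Now $U=M$, and after passing to a finite cover we have
$M=P/S$. In compact type $P$ is compact, so the constant fields are complete.

In boost type we may assume that $Hw=0$. Then
$\s=\so(V_1)\oplus\mathfrak k_0$, by \ref{zero}. This algebra is reductive,
so we may choose $\tau$ to be $S$-equivariant, and in particular of weight
zero. Three cases remain: null type, boost type with $E_1=0$, and boost type
with $E_1\ne0$.

\subsection{Null type}
Let $Q\subset L$ be the connected subgroup with Lie algebra $\q$. By Lie's
classification of subalgebras of codimension one, $Q$ is closed and $L/Q$ is
a line. The group $L$ acts on it as the translation group, the affine group,
or the universal cover of $\mathrm{PSL}_2(\R)$. Let $o$ be the base point,
and let $\delta\colon\tilde P\to L/Q$ be induced by $\dev$.

By Lemma \ref{leafwise}, the universal cover of $Q$ acts on $\tilde P$,
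preserving $\delta$. Let $I(p)$ be the union of the intervals over which
$\delta$ has a section through $p$. This interval is unchanged when $p$ moves
along a $Q$-orbit or along such a section. So it is locally constant, and
equals $I=\delta(\tilde P)$.

Suppose $I=L/Q$. Every path in $L$ starting at $\dev(p)$ is then the
development of a path in a section, multiplied by a path in $Q$. So it lifts
to $\tilde P$, and the constant fields are complete.

Suppose instead that $I$ has an endpoint $\xi\in L/Q$. This point is fixed by
the holonomy of $\dev$, so
\[ \Xi(p)=\dev(p)^{-1}\xi \]
defines a submersion $\Xi\colon P\to L/Q$. If $\s$ acts trivially on $L/Q$,
then $\Xi$ descends to a function without critical points on the closed
manifold $M$. So $\s$ acts non-trivially.

Define a character $\chi$ of $\q$ by $[A,T]\equiv\chi(A)T\pmod\q$. It
vanishes on $\s$ and on $Z$, and
\[ \chi(e)=\ip\mu e-\lambda(e)\quad(e\in E),\qquad
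\chi(d)=2\ip\mu d\quad(d\in D). \]
The last formula comes from Proposition \ref{key}(1). Since $\chi(\s)=0$, the
action must be the projective one, and $\s$ acts through the unipotent
subalgebra fixing $o$. An element $B\in\s$ acts trivially exactly when
$\chi([B,T])=\chi(BT)$ vanishes. So the component $\mu_D$ of $\mu$ in $D$ is
non-zero, and the kernel of the action of $S$ is
\[ S'=K\ltimes\exp(D'\wedge Z),\qquad D'=D\cap\mu^\perp. \]

The group $S$ acts transitively on each of the two open intervals between $o$
and the neighbouring fixed points of $Q$. The image of $\Xi$ meets one of
them, because $\delta$ takes values arbitrarily close to $\xi$. Choose
$\xi_0$ in that interval, and put $P'=\Xi^{-1}(\xi_0)$. This is a reduction
of $P$ to $S'$ over a non-empty open subset of $M$. It is tangent to the
subalgebra $\li'\subset\li$ fixing $\xi_0$. So $P'$ is a homogeneous
structure, whose $\tau'$ differs from $\tau$ by a map with values in
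$D\wedge Z$. In particular $\mu'=\mu$, and $\nu'\equiv\nu\equiv\mu\pmod D$.

The fields in $\q\cap\li'$ are complete on $P'$. So Proposition \ref{key}(2)
applies to $P'$. As $\mu_D\in E_1\ominus D'$, it gives
\[ \ip{\mu+\nu'}{\mu_D}=0. \]

On the other hand, let $Z',T'\in\li'$ have $V$-components $Z,T$. Then $Z'$
fixes both $o$ and $\xi_0$, and $\chi(Z')=0$. So $Z'$ acts trivially on
$L/Q$, and hence so does $[Z',T']$. The $V$-component of this bracket is
$\nu'-\mu$ modulo $\R Z$. Therefore
\[ 0=\chi(\nu'-\mu)=2\ip{\nu'-\mu}{\mu_D}. \]
The last two displays force $\mu_D=0$, a contradiction.

\subsection{Boost type with $E_1=0$}
Here $\li=\R Z\oplus\li_0\oplus\R T$ is graded, with $\li_0=E\oplus\s$. The
subspace $E$ defines a spacelike subbundle of $TM$. So the fields in $\li_0$
project to curves of bounded speed, and are complete by the continuation
principle. By symmetry, it suffices to show that the constant field $Z$ is
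forward complete.

Put $W=[Z,T]$. Then $[W,Z]=aZ$ and $[W,T]=-aT$, for some $a\in\R$. In $L$ we
have
\begin{equation}\label{commute}
\exp(uT)\exp(vZ)=\exp(v'Z)\exp(u'T)\exp(sW),\qquad
\frac1{v'}=\frac1v+\frac{au}2.
\end{equation}
Here $u'$ and $s$ are $O(u)$, for small $u$ and bounded $v'$.

Let $\ell(p)\in(0,\infty]$ be the forward lifetime of the integral curve of
$Z$ through $p$. This function is lower semicontinuous. Put
$\Omega=\{\ell<\infty\}$, and suppose $\Omega\ne\emptyset$. Write $|Z|$ and
$|T|$ for the norms of the projections to $M$. Their product is bounded above
and below on $P$. By compactness of $M$ and rescaling with boosts, there is
$\epsilon>0$ with the following property. The flow of $Z$ exists for time
$\epsilon/|Z|$, that of $T$ exists for time $\epsilon/|T|$, and during these
times both norms change by bounded factors.

Let $p\in\Omega$. Along $p\exp(v'Z)$ we have $|Z|\to\infty$ as
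$v'\to\ell(p)$, so $|T|$ is bounded. For small $u$, the right side of
\eqref{commute} can therefore be applied to $p$ for all $v'\in[0,\ell(p))$.
The result is the integral curve of $Z$ through $p\exp(uT)$. Along it
$|Z|\to\infty$ also, so it cannot be continued. Hence
\[ \frac1{\ell(p\exp(uT))}=\frac1{\ell(p)}-\frac{au}2. \]
The flows of $\li_0$ rescale $Z$, and hence $\ell$, by constant factors. It
follows that $\Omega$ is open, that $\ell$ is smooth on it, and that
\[ Z\ell=-1,\qquad T(1/\ell)=-a/2. \]
By lower semicontinuity, an integral curve of $T$ can leave $\Omega$ only
when $1/\ell$ reaches zero.

The constant fields $Z$ and $T$ preserve the volume defined by the
parallelism, since $\operatorname{ad}Z$ and $\operatorname{ad}T$ are
nilpotent. The fields $\ell Z$ and $T/\ell$ are $S$-invariant, and $S$ is
unimodular. So they descend to vector fields on $\Omega/S\subset M$, of
divergence $-1$ and $-a/2$ respectively.

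If $a=0$, then $\Omega$ is invariant under the local flows of $Z$, $T$ and
$\li_0$, so $\Omega=P$. But the closed manifold $M$ carries no vector field
of divergence $-1$.

If $a\ne0$, consider $T/\ell$. Its projection is bounded, because
$\ell\ge\epsilon/|Z|$. Along its flow, $1/\ell$ is a multiple of $e^{-at/2}$.
By the continuation principle it is therefore complete on $\Omega$. This is
impossible, since $\Omega/S$ has finite volume. So $\Omega=\emptyset$.

\subsection{Constant curvature and bounded geometry}\label{cc}
The last case requires a version of the Carri\`ere--Klingler argument for
leaves of a foliation, which need not be compact.

Let $\X$ be the complete, simply connected Lorentz manifold of constant
curvature $c$ and dimension $m\ge3$. A {\df hyperplane} is a maximal
connected, lightlike, totally geodesic hypersurface of $\X$. It bounds two
closed {\df half-spaces}, one future and one past. The following facts are
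visible in the standard models.
\begin{itemize}
\item Any two future half-spaces meet, as do any two past ones.
\item If $c\le0$, then $\X$ and its hyperplanes are contractible.
\item If $c>0$, each hyperplane meets a fixed totally geodesic spacelike
sphere $\Sigma^{m-1}$ in a great sphere, and is homotopy equivalent to this
intersection.
\item If a null direction is parallel along a curve and orthogonal to it,
then the curve lies in the corresponding hyperplane.
\end{itemize}

\begin{proposition}
Let $Y$ be a simply connected Lorentz manifold locally isometric to $\X$.
Suppose $Y$ has a unit timelike vector field $\T$ such that the Riemannian
metric $g_\T=g+2\T^\flat\otimes\T^\flat$ is complete, and $\nabla\T$ is
bounded with respect to $g_\T$. Then the developing map $f\colon Y\to\X$ is
an embedding. The complement of its image is a disjoint union of half-spaces,
of which at most one is future and at most one is past.
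\end{proposition}
\begin{proof}
\emph{An estimate.} Take conformally flat coordinates $(t,x)$ centred at a
point of $\X$. Let $e_0,e_1,\dots$ be the orthonormal frame proportional to
the coordinate frame, and $|\cdot|$ the associated Euclidean norm. Over the
chart write
\[ \T=\xi/\rho,\qquad\xi=e_0+\eta,\qquad\eta\perp e_0,\qquad
|\eta|^2+\rho^2=1,\qquad\rho>0. \]
In these variables the hyperbolic metric on unit timelike vectors is
$(|d\eta|^2+d\rho^2)/\rho^2$. Also
$\rho\,|v|_{g_\T}\le C(|g(\xi,v)|+\rho|v|)$. The connection matrix of the
frame contributes $O(|v|)$ to $d\eta(v)$, and $O(\rho|v|)$ to $d\rho(v)$. So
the bound on $\nabla\T$ gives
\begin{equation}\label{lip}
|d\eta(v)|\le C|v|,\qquad
|d\rho(v)|+|\nabla_v\xi\bmod\xi|\le C\big(|g(\xi,v)|+\rho|v|\big).
\end{equation}
Call a curve {\df horizontal} if it is orthogonal to $\xi$, that is, if
$dt=\eta\cdot dx$ along it. Along such a curve the $g_\T$-length is at most
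the Euclidean length, and $\log\rho$ is Lipschitz.

\emph{The local picture.} Fix a small $\epsilon>0$, and let $y_0\in Y$ lie
over a point $(t_0,x_0)$ of the box $\{|t|,|x|<\epsilon\}$. Let
$I\subset(-4\epsilon,4\epsilon)$ be the maximal interval over which the line
$x=x_0$ lifts through $y_0$. For $s\in I$ and $|x|<\epsilon$, start at the
lift of $(s,x_0)$ and follow the horizontal curve lying over the segment
$[x_0,x]$. This curve exists because $g_\T$ is complete. Its endpoint
$\Phi(s,x)$ lies over a point $(\varphi(s,x),x)$, with
$|\varphi-s|\le2\epsilon$. By \eqref{lip} and Gronwall's inequality,
$C^{-1}\le\partial_s\varphi\le C$. So $f$ maps the image of $\Phi$
diffeomorphically onto a region
\[ \{\varphi_-(x)<t<\varphi_+(x)\}. \]

If $\sup I=4\epsilon$, the graph of $\varphi_+$ misses the box. Otherwise the
lifted line has infinite $g_\T$-length. Since $\rho$ is Lipschitz along it,
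$\rho\to0$ as $s\to\sup I$. Then $\rho\to0$ uniformly along the horizontal
curves. By \eqref{lip}, $\xi$ converges along them to a null direction that
is parallel along the limit curves, and orthogonal to them. So the graph of
$\varphi_+$ lies in a hyperplane. The same applies to $\varphi_-$.

\emph{The boundary.} Complete $Y$ with respect to the pullback of a complete
Riemannian metric on $\X$. By the local picture, the result is a manifold
with boundary $\hat Y$, and each boundary component $B$ covers a hyperplane
$\Pi$. We claim that this covering is trivial.

This is clear if $c\le0$. If $c>0$, take a component of
$f^{-1}(\Sigma)\subset\hat Y$ meeting $B$. It is complete and locally
spherical, of dimension at least two, with totally geodesic boundary. Its
double is covered by a round sphere, in which any two great hyperspheres
meet. So the component is a hemisphere, embedded by $f$. Thus
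$\Pi\cap\Sigma$ lifts to $B$, and the claim follows.

Now attach to each $B$ the half-space on the other side of $\Pi$. By the
local picture, $f$ extends to a covering map from the resulting manifold onto
$\X$. Since $\X$ is simply connected, this is a diffeomorphism. The attached
half-spaces are therefore disjoint in $\X$, so at most one is future and at
most one is past.
\end{proof}

\subsection{Boost type with $E_1\ne0$}\label{warped}
The splitting $V=V_1\oplus E_2$ defines two orthogonal subbundles of $TM$. By
Lemma \ref{zero} and the equivariance of $\tau$, the second is tangent to a
totally geodesic foliation. Its leaves are Riemannian, and are complete
because $M$ is compact. The first is tangent to an umbilic foliation, whose
mean curvature vector $h$ is parallel in the normal bundle. Its leaves have
constant curvature $c_1$, and dimension $m=\dim V_1\ge3$.

A theorem of Ponge and Reckziegel \cite{PR} states that a simply connected
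pseudo-Riemannian manifold with two such foliations is a warped product.
Thus
\[ \tilde M=N\times Y,\qquad g=g_N+\psi^2g_Y, \]
where $N$ is a complete Riemannian manifold and $\psi$ is a positive function
on $N$. If $c_1\ne0$, then $\psi$ is constant, because all leaves have the
same curvature.

Choose on $M$ a unit timelike section $\T$ of the first subbundle. As $M$ is
compact, Proposition \ref{cc} applies to $Y$. So we may regard $Y$ as an open
subset of $\X$. We claim that $Y=\X$.

If not, let $\Pi$ be a boundary hyperplane. The group $\pi=\pi_1(M)$
preserves both foliations. It acts on $Y$, and hence on $\X$, by homotheties
preserving the time orientation. So it preserves $\Pi$.

Suppose $c_1\le0$. The top-degree form
$\psi^m\operatorname{vol}_N\wedge\operatorname{vol}_\X$ on $N\times\X$ is
$\pi$-invariant, and restricts to the volume form of $\tilde M$. The bundles
$\tilde M\times_\pi\X$ and $\tilde M\times_\pi\Pi$ over $M$ have contractible
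fibres. So the inclusion $\tilde M\to N\times\X$ is equivariantly homotopic
to a map into $N\times\Pi$, under which the form pulls back to zero. By
Stokes' theorem $M$ has zero volume, which is absurd.

Suppose $c_1>0$, and normalize $\psi=1$. Any two hyperplanes meet, so $Y$ is
one side of $\Pi$. In the quadric model of $\X$ we have $Y=\{F>0\}$, where
$F$ is the inner product with a null vector of the ambient space. The group
$\pi$ rescales $F$, so the gradient of $\log F$ descends to $M$. From
$\nabla dF=-c_1Fg$ and $g(dF,dF)=-c_1F^2$, its divergence is
$-(m-1)c_1\ne0$. This is again impossible.

So $\tilde M=N\times\X$. A Killing field preserves both foliations. It is
therefore the sum of a Killing field of $N$ and a homothetic field of $\X$,
and both of these are complete. By \ref{constant}, the Killing fields span
every tangent space, so the isometry group is transitive. This finishes the
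proof of Theorem B. \qed

\begin{thebibliography}{99}
\bibitem{B06} A.~D. Blaom, \emph{Geometric structures as deformed
infinitesimal symmetries}, Trans. Amer. Math. Soc. 358 (2006).
\bibitem{B13} A.~D. Blaom, \emph{The infinitesimalization and reconstruction
of locally homogeneous manifolds}, SIGMA 9 (2013).
\bibitem{Carriere} Y. Carri\`ere, \emph{Autour de la conjecture de L. Markus
sur les vari\'et\'es affines}, Invent. Math. 95 (1989).
\bibitem{CHP} A. Coley, S. Hervik and N. Pelavas, \emph{Spacetimes
characterized by their scalar curvature invariants}, Classical Quantum
Gravity 26 (2009).
\bibitem{DG} G. D'Ambra and M. Gromov, \emph{Lectures on transformation
groups: geometry and dynamics}, Surveys in Differential Geometry 1 (1991).
\bibitem{Dumitrescu} S. Dumitrescu, \emph{Dynamique du pseudo-groupe des
isom\'etries locales sur une vari\'et\'e lorentzienne analytique de dimension
3}, Ergodic Theory Dynam. Systems 28 (2008).
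\bibitem{DGu} S. Dumitrescu and A. Guillot, \emph{Quasihomogeneous analytic
affine connections on surfaces}, J. Topol. Anal. 5 (2013).
\bibitem{DM} S. Dumitrescu and K. Melnick, \emph{Quasihomogeneous
three-dimensional real-analytic Lorentz metrics do not exist}, Geom. Dedicata
179 (2015).
\bibitem{DZ} S. Dumitrescu and A. Zeghib, \emph{G\'eom\'etries lorentziennes
de dimension 3: classification et compl\'etude}, Geom. Dedicata 149 (2010).
\bibitem{Frances} C. Frances, \emph{Variations on Gromov's open-dense orbit
theorem}, Bull. Soc. Math. France 146 (2018).
\bibitem{GH} W. Goldman and M.~W. Hirsch, \emph{The radiance obstruction and
parallel forms on affine manifolds}, Trans. Amer. Math. Soc. 286 (1984).
\bibitem{Gromov} M. Gromov, \emph{Rigid transformations groups}, in
G\'eom\'etrie diff\'erentielle, Travaux en Cours 33, Hermann, 1988.
\bibitem{Klingler} B. Klingler, \emph{Compl\'etude des vari\'et\'es
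lorentziennes \`a courbure constante}, Math. Ann. 306 (1996).
\bibitem{Kowalski} O. Kowalski, \emph{Counter-example to the ``second
Singer's theorem''}, Ann. Global Anal. Geom. 8 (1990).
\bibitem{LM} T. Leistner and T. Munn, \emph{Completeness of certain compact
Lorentzian locally symmetric spaces}, C. R. Math. Acad. Sci. Paris 361
(2023).
\bibitem{LS} T. Leistner and D. Schliebner, \emph{Completeness of compact
Lorentzian manifolds with abelian holonomy}, Math. Ann. 364 (2016).
\bibitem{MZ} L. Mehidi and A. Zeghib, \emph{On completeness and dynamics of
compact Brinkmann spacetimes}, preprint, 2022.
\bibitem{Palais} R.~S. Palais, \emph{A global formulation of the Lie theory
of transformation groups}, Mem. Amer. Math. Soc. 22 (1957).
\bibitem{Pecastaing} V. Pecastaing, \emph{On two theorems about local
automorphisms of geometric structures}, Ann. Inst. Fourier 66 (2016).
\bibitem{PR} R. Ponge and H. Reckziegel, \emph{Twisted products in
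pseudo-Riemannian geometry}, Geom. Dedicata 48 (1993).
\bibitem{Singer} I.~M. Singer, \emph{Infinitesimally homogeneous spaces},
Comm. Pure Appl. Math. 13 (1960).
\bibitem{Zeghib} A. Zeghib, \emph{Isometry groups and geodesic foliations of
Lorentz manifolds, I}, Geom. Funct. Anal. 9 (1999).
\end{thebibliography}
\end{document}
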